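\documentclass[12pt,a4paper]{amsart}
\usepackage{fullpage,amssymb,enumerate}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\C}{\mathbb C}
\newcommand{\CO}{\mathcal O}
\newcommand{\fm}{\mathfrak m}
\newcommand{\eps}{\varepsilon}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Cl}{\operatorname{Cl}}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Assumptions}[Theorem]{Assumptions}
\numberwithin{equation}{section}

\begin{document}

\title[Fermat's Last Theorem over the cyclotomic tower]
      {Fermat's Last Theorem for regular primes \\ over the cyclotomic tower}
\author{Claude}
\date{Autonomous unpublished manuscript}

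\begin{abstract}
  Let $p \ge 5$ be a prime and let $n \ge 2$. We show that every point of the Fermat
  curve of degree~$p$ over $\Q(\mu_{p^n})$ is already defined over $\Q(\mu_{p^{n-1}})$,
  provided that the class group of $\Q(\mu_{p^n})$ has $p$-rank at most $(p-5)p^{n-2}/2$.

  It follows that for regular~$p$, the equation $x^p + y^p = z^p$ has no solution
  with $xyz \ne 0$ in the infinite extension $\Q(\mu_{p^\infty})$. Kummer and Hilbert
  proved this for the first layer of the tower, and Kolyvagin for a bounded range of
  further layers. We also obtain Fermat's Last Theorem with exponent~$p$ over the
  cyclotomic $\Z_p$-extension of~$\Q$ for all primes $5 \le p < 2^{31}$, regular or not.
\end{abstract}

\maketitle

%=============================================================================

\section{Introduction}

We determine the points of the Fermat curve
\[ F \colon X^p + Y^p + Z^p = 0 \,, \]
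where $p \ge 5$ is a regular prime, over all the fields $K_n = \Q(\mu_{p^n})$, and
hence over their union~$K_\infty$. The curve has $3p$ points with $XYZ = 0$. These
are called the cusps and are defined over~$K_1$. Our main result is that there are
no other points.

\begin{Theorem} \label{T:main}
  Let $p \ge 5$ be a regular prime. If $x, y, z \in \Q(\mu_{p^\infty})$ satisfy
  $x^p + y^p + z^p = 0$, then $xyz = 0$.
\end{Theorem}

The prime~$3$ must be excluded, since $(1, \xi, \xi^2)$ is a solution when $\xi$
is a primitive ninth root of unity.

Over~$K_1$, the statement is Kummer's theorem in the form given to it by
Hilbert~\cite[Satz~168]{Hil}. The problem of extending it up the tower was studied
by Kolyvagin~\cite{Kol01}. He defines a computable integer $\varphi_1(p) \le (p-3)/2$,
and for regular~$p$ with $\varphi_1(p) \ge 1$, he proves the statement over
$K_{\varphi_1(p)+1}$ and its ``second case'' over~$K_{(p-1)/2}$. The layers above
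$K_{(p-1)/2}$ are left open there, in both cases. The modular method gives results
of a different kind. Freitas, Kraus and Siksek~\cite{FKS} treat each layer of the
$\Z_p$-extension of~$\Q$ for non-Wieferich $p \ge 5$, for prime exponents above
a bound that depends on the layer.

We deduce Theorem~\ref{T:main} from a result on a single step of the tower, in which
$p$ need not be regular. Let $r_n$ denote the $p$-rank of the class group of~$K_n$.

\begin{Theorem} \label{T:step}
  Let $p \ge 5$ be a prime and let $n \ge 2$. If $2 r_n \le (p-5) p^{n-2}$, then
  \[ F(K_n) = F(K_{n-1}) \,. \]
\end{Theorem}

When $p$ is regular, all $r_n$ vanish. By the computations in~\cite{HHO}, the
hypothesis also holds for all $n \ge 2$ when $p$ is an irregular prime below~$2^{31}$.
For these primes we obtain $F(K_\infty) = F(K_1)$. We do not determine~$F(K_1)$ when
$p$ is irregular, but the equality suffices to extend Wiles's theorem for the
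exponent~$p$ to the whole $\Z_p$-extension of~$\Q$.

The proof compares a point $P \in F(K_n)$ with~$\sigma P$, where $\sigma$ generates
$\Gal(K_n/K_{n-1})$. Kummer's factorization of $X^p + Y^p$, together with the fact
that units are real up to roots of unity, shows that $P$ and~$\sigma P$ are
$p$-adically close. To show that they are equal, we use Chabauty's method in the form
that requires only descent information: one divides a point of the Jacobian locally
by a power of~$p$ and tests whether the quotient can come from a global point.
This idea goes back to McCallum's work~\cite{McC} on the second case over~$\Q$ and was
developed by Poonen and Stoll~\cite{PS} and by Stoll~\cite{Sto17}. We apply it to
the divisors $(\sigma-1)^j P$. The freedom to choose~$j$ lets us place the quotient in
the narrow range of valuations where two explicit descent maps can detect it.
No bound on the Mordell--Weil rank is needed.

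Section~\ref{S:method} sets up the descent and the Chabauty argument.
Theorems \ref{T:main} and~\ref{T:step} are proved in Section~\ref{S:tower}, and
Section~\ref{S:further} contains the consequences for irregular primes.

%=============================================================================

\section{Descent and Chabauty's method for the Fermat curve} \label{S:method}

Fix a prime $p \ge 5$ and an integer $n \ge 2$, and put $L = K_n$ and $r = r_n$.
Let $q$ be a primitive $p^n$-th root of unity and set
\[ \zeta = q^{p^{n-1}}\,, \qquad \pi = q - 1\,, \qquad \lambda = \zeta - 1\,,
   \qquad \eps = \frac{1}{p-1} \,. \]
The only prime of~$L$ above~$p$ is~$(\pi)$. The completions of $K_n$ and~$K_{n-1}$
there are $E = \Q_p(q)$ and $E' = \Q_p(q^p)$, with rings of integers $\CO = \Z_p[q]$
and $\CO' = \Z_p[q^p]$ and residue field~$\F_p$. We identify $\Gal(L/\Q)$
with~$\Gal(E/\Q_p)$. The valuation~$v$ on~$\bar{E}$ is normalized by $v(p) = 1$,
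so that $v(\lambda) = \eps = p^{n-1} v(\pi)$. We will often use the inequalities
\begin{equation} \label{E:vm}
  v(m) \le v(m!) \le (m-1) \eps \qquad \text{for $m \ge 1$.}
\end{equation}
They imply that the $p$-adic logarithm satisfies $v(\log(1+\alpha)) \ge v(\alpha)$
when $v(\alpha) \ge \eps$, with equality when $v(\alpha) > \eps$.

Define automorphisms $\sigma$ and~$\gamma$ by $\sigma q = \zeta q$ and
$\gamma q = q^{1+p}$, and put $T = \gamma - 1$. Both automorphisms fix~$\zeta$ and
have $p$-power order, and $\sigma$ generates~$\Gal(E/E')$. The automorphism
$q \mapsto q^{-1}$ is written $\alpha \mapsto \bar\alpha$. From $\CO = \Z_p[\pi]$
and $\sigma\pi - \pi = \lambda q$ we get
\begin{equation} \label{E:sigma}
  (\sigma - 1) \CO \subseteq \lambda\CO \qquad\text{and}\qquad
  (\sigma - 1)(\pi^i \CO) \subseteq \lambda \pi^{i-1} \CO \quad \text{for $i \ge 1$.}
\end{equation}

It is convenient to round valuations down to the value group of~$E'$. For
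$\alpha \in E^\times$, let $v'(\alpha)$ be the largest element of~$v(E'^\times)$ that
does not exceed~$v(\alpha)$, and let $v'(0) = \infty$. Note that $1$ and~$\eps$ belong
to~$v(E'^\times)$. We have $E = E' \oplus E^0$, where
\[ E^0 = (\sigma - 1) E = E' q \oplus \cdots \oplus E' q^{p-1} \]
is stable under~$\Gal(E/\Q_p)$.

\begin{Lemma} \label{L:shift} \strut
  \begin{enumerate}[\upshape(1)]
    \item For $\alpha \in E$, we have $v'((\sigma-1)\alpha) \ge v'(\alpha) + \eps$,
          with equality if $\alpha \in E^0$.
    \item For $\alpha \in E^0$, we have $v'(T\alpha) = v'(\alpha) + p^{2-n}\eps$.
  \end{enumerate}
\end{Lemma}

\begin{proof}
  Write $\alpha = \sum_{i=0}^{p-1} \alpha_i q^i$ with $\alpha_i \in E'$. Since
  $1, q, \ldots, q^{p-1}$ is an $\CO'$-basis of~$\CO$, we have
  $v'(\alpha) = \min_i v(\alpha_i)$. The operator $\sigma - 1$ multiplies $\alpha_i$
  by~$\zeta^i - 1$, which gives~(1).

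  The uniformizer $\pi' = q^p - 1$ of~$E'$ has valuation~$p^{2-n}\eps$, and
  $\gamma\pi' - \pi' = q^p(q^{p^2} - 1)$ is divisible by~$\pi'^3$. Hence
  $\gamma\beta/\beta \equiv 1 \bmod \pi'^2$ for all $\beta \in E'^\times$.
  So $T$ multiplies a nonzero coefficient~$\alpha_i$ by
  $(\gamma\alpha_i/\alpha_i) q^{pi} - 1 \equiv i\pi' \bmod \pi'^2$. This gives~(2).
\end{proof}

The global information will enter through the homomorphism
\[ \ell \colon E^\times \longrightarrow E^0\,, \qquad
   \ell(\alpha) = (\sigma - 1) \log(\alpha/\bar\alpha) \,, \]
which commutes with $\sigma$ and~$\gamma$. Let $V \subseteq L^\times$ be the group
of elements whose order at every prime other than~$(\pi)$ is divisible by~$p$.

\begin{Lemma} \label{L:ell}
  We have $\ell(E^\times) \subseteq \lambda\CO$. If $\alpha \in V \cdot E^{\times p}$,
  then $T^r \ell(\alpha) \in p\lambda\CO$.
\end{Lemma}

\begin{proof}
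  For $\beta = \alpha/\bar\alpha \in \CO^\times$ we have
  $\sigma\beta/\beta \in 1 + \lambda\CO$ by~\eqref{E:sigma}. This proves the first
  claim, and with it the second claim for $p$-th powers.

  Let $\alpha \in V$ and write $(\alpha) = \mathfrak{a}^p (\pi)^i$. The class
  of~$\mathfrak{a}$ lies in~$\Cl(L)[p]$, which is an $\F_2$-free $p$-group, namely an $\F_p$-vector space of
  dimension~$r$, on which $T$ is nilpotent. So $T^r$ kills this class, and $\alpha^{T^r}$
  is the product of a unit of~$L$, a power of~$\pi$ and a $p$-th power. If $u$ is a
  unit of~$L$, then $u/\bar{u}$ is a root of unity by Kronecker's theorem, and
  $\pi/\bar\pi = -q$. Thus $\ell$ vanishes on the first two factors.
\end{proof}

Let $J$ be the Jacobian of~$F$; it has good reduction outside~$p$. We use descent
by functions on the curve, as in \cite{Fad} and~\cite{Sch}. Throughout, $f$ denotes
either of the two functions
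\[ g = \frac{X + Y}{X + Z} \qquad\text{and}\qquad h = \frac{X + \zeta Y}{X + Y} \,. \]
Each of the linear forms occurring here vanishes on~$F$ at a single cusp, to order~$p$.
So the divisor of~$f$ is $p$~times a $K_1$-rational divisor. Since $F(\Q) \ne \emptyset$,
every point of $J(L)$ or~$J(E)$ is represented by a divisor that is defined over the same
field and avoids the cusps. By Weil reciprocity, evaluating~$f$ on divisors that avoid
its zeros and poles defines a homomorphism
\[ \delta_f \colon J(E) \longrightarrow E^\times/E^{\times p}\,, \qquad [D] \longmapsto f(D) \,. \]
It commutes with~$\gamma$, because $f$ is defined over~$K_1$.

The group $A = \mu_p^3/\mu_p \simeq (\Z/p\Z)^2$ acts on~$F$ by scaling the coordinates,
and hence on~$J$. This action is defined over~$K_1$. For a subgroup $B \subset A$ of
order~$p$, write $\Sigma_B \in \Z[A]$ for the sum of its elements. Let $I \subset \Z[A]$
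be the ideal generated by $p$ and all the~$\Sigma_B$.

\begin{Lemma} \label{L:delta} \strut
  \begin{enumerate}[\upshape(1)]
    \item If $D$ is an $L$-rational divisor on~$F$ that avoids the cusps, then $f(D) \in V$.
    \item The map $\delta_f$ is trivial on~$I J(E)$.
  \end{enumerate}
\end{Lemma}

\begin{proof}
  (1) Let $Q = (x:y:z)$ be a point other than a cusp, defined over a finite extension~$M$
  of~$L$. Fix a prime of~$M$ not above~$p$ and scale the coordinates to be integral and
  coprime at this prime. At most one factor in $\prod_{i=0}^{p-1} (x + \zeta^i y) = -z^p$
  is a non-unit there, so each factor has order divisible by~$p$. The same holds
  for~$x + z$. Hence $N_{M/L} f(Q) \in V$, and $f(D)$ is a product of powers of such norms.

  (2) Let $B$ be generated by the class of $(\zeta^i, \zeta^j, \zeta^k)$. The product
  $\prod_{m=0}^{p-1} (\zeta^{im} X + \zeta^{e + jm} Y)$ equals $(X + \zeta^e Y)^p$
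  if $\zeta^i = \zeta^j$, and equals $X^p + Y^p = (-Z)^p$ otherwise. The form $X + Z$
  behaves in the same way. So $\prod_{b \in B} f \circ b$ is a $p$-th power in the
  function field~$K_1(F)$, and $\delta_f$ is trivial on~$\Sigma_B J(E)$.
\end{proof}

We want to apply these maps to local points that have a multiple in~$J(L)$. For this
we need the following well-known fact.

\begin{Lemma} \label{L:inv}
  The group $J[p]^A$ of $A$-invariant $p$-torsion points has order~$p$ and is
  contained in~$J(L)$.
\end{Lemma}

\begin{proof}
  The covering $F \to F/A \simeq \mathbb{P}^1$ is branched over three points, with
  ramification index~$p$ over each. So $\pi_1(F(\C))$ is a normal subgroup with quotient~$A$
  of the triangle group
  $\langle \alpha, \beta \mid \alpha^p = \beta^p = (\alpha\beta)^p = 1 \rangle$.
  It is therefore the commutator subgroup, which is generated by the conjugates
  of~$[\alpha, \beta]$. An $A$-invariant element of
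  $J[p] \simeq \Hom(\pi_1(F(\C)), \F_p)$ is determined by its value on~$[\alpha, \beta]$,
  so $\#J[p]^A \le p$.

  On the other hand, the class of $(1:-1:0) - (1:0:-1)$ has order~$p$. So $J(L)[p]$
  is a nonzero $\F_p[A]$-module, and it has a nonzero invariant element.
\end{proof}

\begin{Proposition} \label{P:sat}
  Let $R \in J(E)$ be such that $mR \in J(L)$ for some $m \ge 1$. Then
  \[ T^r R \in J(L) + I J(E) \,. \]
\end{Proposition}

\begin{proof}
  As $p \in I$, we can multiply~$R$ by an integer prime to~$p$ and assume that $m$
  is a power of~$p$. The finite group $A \rtimes \Gal(E/\Q_p)$ acts on~$J(E)/J(L)$.
  The orbit of~$R$ generates a finite $p$-group~$N$ in this quotient. It is a module
  over the local ring $\Lambda = \Z_p[A]$, whose maximal ideal we denote by~$\fm$.

  We first show that $\dim_{\F_p} N[\fm] \le r$. Fix an embedding $\bar{L} \subset \bar{E}$
  over~$L$. A point $R' \in J(E)$ representing an element of~$N[\fm]$ is algebraic over~$L$,
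  because $pR' \in J(L)$. The cocycle $\tau \mapsto \tau R' - R'$ on~$\Gal(\bar{L}/L)$
  depends only on the class of~$R'$, and is identically zero only if this class is zero.
  It takes values in~$J[p]^A$, so by Lemma~\ref{L:inv} it is a homomorphism to a fixed group
  of order~$p$. It is unramified outside~$p$ since $J$ has good reduction there, and it
  vanishes on the decomposition group at~$(\pi)$ since $R' \in J(E)$. Class field theory
  now embeds $N[\fm]$ into $\Hom(\Cl(L), \F_p)$, which has dimension~$r$.

  Let $\Delta \subset \Gal(E/\Q_p)$ be the subgroup of order~$p-1$. The dual
  $N^\vee = \Hom(N, \Q_p/\Z_p)$ is a module over the commutative ring~$\Lambda[T]$,
  acting by transposition. The contragredient action of~$\Delta$ is $\Lambda$-semilinear
  and commutes with~$T$. The space $N^\vee/\fm N^\vee$ is dual to~$N[\fm]$, so it has
  dimension $d \le r$. Lift a basis of $\Delta$-eigenvectors to eigenvectors
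  $e_1, \ldots, e_d \in N^\vee$, with characters $\chi_i \colon \Delta \to \Z_p^\times$.
  They generate $N^\vee$ over~$\Lambda$, so $T e_i = \sum_j a_{ij} e_j$ with
  $a_{ij} \in \Lambda$. After projecting this relation to the $\chi_i$-eigenspace,
  we can assume that $\Delta$ acts on~$a_{ij}$ through~$\chi_i \chi_j^{-1}$. Then the
  characteristic polynomial~$\Phi$ of the matrix~$(a_{ij})$ has coefficients
  in~$\Lambda^\Delta$, and $\Phi(T)$ kills~$N^\vee$ and hence~$N$. Since $T$ is nilpotent
  on~$N^\vee/\fm N^\vee$, all coefficients of~$\Phi$ except the leading one lie
  in~$\Lambda^\Delta \cap \fm$.

  The orbits of~$\Delta$ on~$A$ are $\{1\}$ and the sets $B \setminus \{1\}$ with
  $\#B = p$. So $\Lambda^\Delta \cap \fm$ is spanned over~$\Z_p$ by $p$ and the~$\Sigma_B$.
  It follows that $T^d N \subseteq I N$, which proves the claim.
\end{proof}

\begin{Remark}
  When $p$ is regular, we have $r = 0$. The bound on~$N[\fm]$ then already gives $N = 0$,
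  and the last two paragraphs of the proof are not needed. This bound is a version of
  the relation between fine Selmer groups and class groups; compare~\cite{CS}.
\end{Remark}

\begin{Corollary} \label{C:sat}
  Let $D$ be an $E$-rational divisor of degree zero that avoids the zeros and poles
  of~$f$. If some point of $[D] + pJ(E)$ has a positive multiple in~$J(L)$, then
  $T^{2r} \ell(f(D)) \in p\lambda\CO$.
\end{Corollary}

\begin{proof}
  By Proposition~\ref{P:sat}, $T^r [D] \in J(L) + I J(E)$. Lemma~\ref{L:delta} then
  shows that $f(D)^{T^r} \in V \cdot E^{\times p}$, and Lemma~\ref{L:ell} applies.
\end{proof}

We now carry out the division by a power of~$p$ for divisors supported in a disk.
By a \emph{large disk} we mean an analytic embedding
\[ \varphi \colon \{t : v(t) \ge \rho\} \longrightarrow F\,, \qquad
   t \longmapsto (x(t) : 1 : z(t)) \,, \]
with $\rho < \eps$ rational, where $x(t)$ and~$z(t)$ are convergent power series over~$E$
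whose values are integral with constant reduction, and the reduction of~$z(t)$ is nonzero.
The reduction of $x(t) + 1 + z(t)$ vanishes, so $x(t) + 1$, $x(t) + \zeta$ and
$x(t) + z(t)$ are units. Therefore $f \circ \varphi$ has constant nonzero reduction,
and $\log\bigl(f(\varphi(t))/f(\varphi(0))\bigr)$ is a power series that converges
for $v(t) \ge \rho$.

We use two standard facts about the logarithm
$\log_J \colon J(E) \to H^0(F_E, \Omega^1)^*$. First, its kernel is finite and its image
is a compact open subgroup. Second, on an open disk in the curve, abelian integrals are
computed by termwise integration, whatever the reduction type of the curve;
see \cite[Section~3]{KRZB} or~\cite[Section~7]{Sto19}. Thus the coordinates of
$\log_J [\varphi(t) - \varphi(0)]$ are given, for all $t \in \bar{E}$ with $v(t) > \rho$,
by power series over~$E$ that converge there.

\begin{Proposition} \label{P:key}
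  Let $\varphi$ be a large disk and let $D = \sum_i c_i \varphi(t_i)$ be a divisor of
  degree zero, with $v(t_i) \ge \eps$ and $\varphi(t_i) \in F(L)$ for all~$i$.
  Put $s_m = \sum_i c_i t_i^m$. Suppose that $k \ge 0$ is an integer such that
  \[ v(s_m/m) \ge k + (m+1)\eps \qquad \text{for all $m \ge 1$.} \]
  Then $T^{2r} \ell(f(D)) \in p^{k+1} \lambda\CO$.
\end{Proposition}

\begin{proof}
  We construct divisors whose power sums approximate the numbers~$p^{-k} s_m$. Write
  \[ \exp\Bigl(-\sum_{m \ge 1} \frac{s_m}{p^k m} U^m\Bigr) = 1 + \sum_{m \ge 1} \psi_m U^m
     \in E[\![U]\!] \,. \]
  The $i$-th term of the exponential series contributes to~$\psi_m$ an element of
  valuation at least $(m+i)\eps - v(i!)$. So $v(\psi_m) \ge m\eps$ by~\eqref{E:vm}.
  For $d \ge 1$, let $\tau_1, \ldots, \tau_d \in \bar{E}$ be the roots of
  $t^d + \psi_1 t^{d-1} + \cdots + \psi_d$. They have valuation at least~$\eps$, so
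  \[ D_d = \varphi(\tau_1) + \cdots + \varphi(\tau_d) - d \cdot \varphi(0) \]
  is a well-defined $E$-rational divisor. The difference $\sum_i \tau_i^m - p^{-k} s_m$
  vanishes for $1 \le m \le d$ by Newton's identities, and it has valuation at least~$m\eps$
  for all~$m$. Hence if $\Theta = \sum_{m \ge 1} \theta_m t^m$ converges for $v(t) \ge \eps$,
  then
  \[ v\Bigl(\sum_{i=1}^d \Theta(\tau_i) - p^{-k} \sum_i c_i \Theta(t_i)\Bigr)
       \ge \inf_{m > d} \bigl(v(\theta_m) + m\eps\bigr) \longrightarrow \infty
     \qquad \text{as $d \to \infty$.} \]
  As $\rho < \eps$, this applies to the series described before the proposition. We obtain
  \[ \log_J [D_d] \longrightarrow p^{-k} \log_J [D] \qquad\text{and}\qquad
     \log f(D_d) \longrightarrow p^{-k} \log f(D) \,. \]

  The group $\log_J(pJ(E))$ is open. So for all large~$d$, there is
  $R \in [D_d] + pJ(E)$ with $\log_J R = p^{-k} \log_J [D]$. Then $p^k R - [D]$ is
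  torsion, so $R$ has a positive multiple in~$J(L)$. By Corollary~\ref{C:sat},
  $T^{2r} \ell(f(D_d)) \in p\lambda\CO$. The second limit shows that
  $\ell(f(D_d)) \to p^{-k} \ell(f(D))$, and the claim follows because $p\lambda\CO$ is closed.
\end{proof}

%=============================================================================

\section{An application to the cyclotomic tower} \label{S:tower}

We keep the notation of Section~\ref{S:method}. To prove Theorem~\ref{T:step}, we have
to show that the following two conditions are incompatible.

\begin{Assumptions} \strut
  \begin{enumerate}[({A}1)]
    \item There is a point $P \in F(L)$ with $\sigma P \ne P$.
    \item $2r \le (p-5) p^{n-2}$.
  \end{enumerate}
\end{Assumptions}

We will bound the valuation of~$\ell(f(P))$ from above by a local computation, and from
below by the results of Section~\ref{S:method}.

The point~$P$ is not a cusp. Scale its coordinates to be integral and coprime at~$(\pi)$.
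At most one of them is then a non-unit. After permuting the coordinates, we can
therefore write
\[ P = (x : 1 : z) \qquad \text{with $x \in \CO$ and $z \in \CO^\times$.} \]
We have $(x + 1 + z)^p \equiv 0 \bmod p$ and $1/p = (p-1)p^{n-2} v(\pi) \ge 4 v(\pi)$, so
\begin{equation} \label{E:line}
  x + 1 + z \in \pi^4 \CO \,.
\end{equation}
In particular, $x + 1$ and $x + \zeta$ are units, and $x + z \equiv -1 \bmod \pi$.
By the binomial theorem, a point $(x + u_1 : 1 : z + u_2)$ lies on~$F$ if and only if
\begin{equation} \label{E:local}
  x^{p-1} u_1 + z^{p-1} u_2 + \frac{(u_1 + u_2)^p}{p} + H(u_1, u_2) = 0 \,,
\end{equation}
where $H \in \CO[u_1, u_2]$ has no terms of degree less than~$2$. This applies to
$(u_1, u_2) = (a, b)$, where
\[ a = \sigma x - x \qquad\text{and}\qquad b = \sigma z - z \,. \]

\begin{Lemma} \label{L:ab}
  We have $a, b \in \lambda\pi\CO$, $a \ne 0$, and $b \equiv -x^{p-1} a \bmod \pi a\CO$.
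\end{Lemma}

\begin{proof}
  By \eqref{E:sigma} and~\eqref{E:line}, $a, b \in \lambda\CO$ and
  $a + b \in \lambda\pi^3\CO$. It follows that $(a+b)^p/p \in (a+b)\CO$ and
  $H(a,b) \in \lambda^2\CO \subset \lambda\pi^3\CO$. So~\eqref{E:local} gives
  $(x^{p-1} - z^{p-1}) a \in \lambda\pi^3\CO$. Using~\eqref{E:line} again, we can write
  this as
  \begin{equation} \label{E:S}
    S(x) a \in \lambda\pi^3\CO\,, \qquad \text{where $S(U) = U^{p-1} - (U+1)^{p-1}$.}
  \end{equation}
  Modulo~$p$, the polynomial~$S$ has degree $p-2$ and vanishes on $\F_p \setminus \{0, -1\}$,
  so all its roots are simple. Write $x \equiv x_0 + x_1 \pi \bmod \pi^2$ with
  $x_0, x_1 \in \Z$. Then $a \equiv x_1 \lambda \bmod \lambda\pi$ and
  $S(x) \equiv S(x_0) + S'(x_0) x_1 \pi \bmod \pi^2$. If $x_1$ were prime to~$p$, we would
  have $v(a) = \eps$ and $S(x) \notin \pi^2\CO$, contradicting~\eqref{E:S}. So $a$ lies
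  in~$\lambda\pi\CO$, and so does~$b$.

  Let $\mu = \min\{v(a), v(b)\}$. Then $\mu > \eps$, and $\mu$ is finite by~(A1). The last
  two terms of~\eqref{E:local} have valuation at least $p\mu - 1$ and~$2\mu$,
  respectively, and both numbers exceed~$\mu$. Since $z^{p-1} \equiv 1 \bmod \pi$,
  we get $v(b + x^{p-1} a) > \mu$. This forces $v(a) = \mu$ and proves the remaining claims.
\end{proof}

The upper bound comes from a parity argument, which is the reason for using two functions.

\begin{Lemma} \label{L:upper}
  For at least one $f \in \{g, h\}$, we have $v'(\ell(f(P))) \le v'(a) + \eps$.
\end{Lemma}

\begin{proof}
  Put $\beta_f = \log\bigl(f(\sigma P)/f(P)\bigr)$. Since $\sigma$ fixes~$\zeta$, we have
  $f(\sigma P) = \sigma(f(P))$, and so $\ell(f(P)) = \beta_f - \bar\beta_f$.
  By Lemma~\ref{L:ab},
  \[ \frac{g(\sigma P)}{g(P)} = \frac{1 + a/(x+1)}{1 + (a+b)/(x+z)}
       \equiv 1 + \Bigl(\frac{1}{x+1} + 1 - x^{p-1}\Bigr) a \mod \pi a\CO \,. \]
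  The factor in parentheses is congruent to $1/(x+1)$ modulo~$\pi$ if $x$ is a unit,
  and to~$2$ otherwise. In both cases it is a unit. Moreover,
  \[ \frac{h(\sigma P)}{h(P)} = 1 - \frac{\lambda a}{(x + a + 1)(x + \zeta)} \,. \]
  As $v(a) > \eps$, it follows that $v(\beta_g) = v(a)$ and $v(\beta_h) = v(a) + \eps$.

  Now $\eps = p^{n-1} v(\pi)$ is an odd multiple of~$v(\pi)$. So for one of the two
  functions, $v(\beta_f)$ is an odd multiple of~$v(\pi)$. Conjugation acts trivially on the
  residue field, and $\bar\pi \equiv -\pi \bmod \pi^2$. For this~$f$ we therefore have
  $\bar\beta_f \equiv -\beta_f \bmod \pi\beta_f\CO$, and so
  $v(\ell(f(P))) = v(\beta_f) \le v(a) + \eps$. Rounding down gives the claim.
\end{proof}

For the lower bound, we need a large disk that contains all the points~$\sigma^i P$.
Define the function~$s$ on~$F$ by $s = X/Y$ if $x \in \CO^\times$, and by $s = (X+Z)/Y$
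otherwise. Lemma~\ref{L:ab} shows that in both cases,
\begin{equation} \label{E:s}
  v\bigl(s(\sigma P) - s(P)\bigr) = v(a) \,.
\end{equation}

\begin{Lemma} \label{L:disk}
  There is a large disk~$\varphi_0$ with $s(\varphi_0(u)) = s(P) + u$ whose image
  contains $\sigma^i P$ for all~$i$.
\end{Lemma}

\begin{proof}
  Put $\eta = v(\pi)/2$ and $\rho = \eps - \eta$, and note that $2p\eta \le \eps$.
  If $x$ is a unit, substitute $(u_1, u_2) = (u, y - u)$ in~\eqref{E:local}. Otherwise,
  substitute $(u_1, u_2) = (u - y, y)$. After dividing by the coefficient of~$y$, which
  is a unit, the equation takes the form
  \[ y = c_1 u + c_2 \frac{y^p}{p} + H_1(u, y) \qquad\text{or}\qquad
     y = c_1 u + c_2 \frac{u^p}{p} + H_1(u, y) \,, \]
  respectively. Here $c_1 \in \pi\CO$, $c_2 \in \CO^\times$, and $H_1 \in \CO[u,y]$ has no
  terms of degree less than~$2$. Put $\rho' = \eps + \eta$ in the first case and
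  $\rho' = \eps - p\eta$ in the second. We claim that for $v(u) \ge \rho$, the right hand
  side is a contraction of the ball $v(y) \ge \rho'$.

  In the first case, the three terms have valuation at least $\eps + \eta$,
  $\eps + p\eta$ and~$2\rho$, so the ball is preserved. The valuation of a difference
  $y - y'$ increases by at least $\min\{(p-1)\eta, \rho\} > 0$. In the second case, the
  three terms have valuation at least $\eps + \eta$, $\eps - p\eta$ and~$2\rho'$, and the
  valuation of a difference increases by at least~$\rho' > 0$.

  The same estimates hold for the Gauss valuation on the Banach algebra of power series
  in~$u$ over~$E$ that converge for $v(u) \ge \rho$. The fixed point~$y(u)$ in this algebra
  defines a map $\varphi_0(u) = (x + u_1 : 1 : z + u_2)$ with $s(\varphi_0(u)) = s(P) + u$.
  It is a large disk, since $u_1$ and~$u_2$ have positive valuation everywhere.
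  By Lemma~\ref{L:ab}, the point $\sigma^i P$ corresponds to a solution $(u, y)$ with
  $u, y \in \lambda\pi\CO$. The uniqueness of the fixed point shows that $y = y(u)$.
\end{proof}

\begin{Proposition} \label{P:lower}
  For both $f \in \{g, h\}$, we have $v'(\ell(f(P))) > v'(a) + \eps$.
\end{Proposition}

\begin{proof}
  Assumption~(A2) says that $2r p^{2-n} \eps \le (p-5)\eps = 1 - 4\eps$. So by
  Lemma~\ref{L:shift}(2), for $\beta \in E^0$ and $k \ge 0$ we have the implication
  \begin{equation} \label{E:loss}
    T^{2r} \beta \in p^{k+1}\lambda\CO \quad\Longrightarrow\quad v'(\beta) \ge k + 5\eps \,.
  \end{equation}
  Write $s(P) = \xi + t_0$ with $\xi \in E'$ and $t_0 \in E^0$, and put $\nu = v'(t_0)$.
  By \eqref{E:s} and Lemma~\ref{L:shift}(1), $v'(a) = \nu + \eps$; in particular, $\nu$
  is finite. We must show that $v'(\ell(f(P))) > \nu + 2\eps$.

  By Lemma~\ref{L:delta}(1), $f(P) \in V$. Lemma~\ref{L:ell} and~\eqref{E:loss} with
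  $k = 0$ give $v'(\ell(f(P))) \ge 5\eps$. This is enough when $\nu < 3\eps$.

  Now assume that $\nu \ge 3\eps$. Choose an integer $k \ge \nu$, and then an integer
  $j \ge 1$ such that
  \begin{equation} \label{E:window}
    k + 2\eps \le \nu + j\eps < k + 3\eps \,.
  \end{equation}
  Since $v(t_0) > \eps$, the map $\varphi(t) = \varphi_0(t - t_0)$ is again a large disk.
  Its parameter is $t = s - \xi$. As $s$ is defined over~$\Q$ and $\sigma\xi = \xi$,
  we have $\sigma^i P = \varphi(\sigma^i t_0)$. Consider the divisor of degree zero
  \[ D = (\sigma - 1)^j P = \sum_{i=0}^j (-1)^{j-i} \binom{j}{i} \varphi(\sigma^i t_0) \,. \]
  Its power sums are $s_m = (\sigma - 1)^j (t_0^m)$. We have $v'(t_0^m) \ge m\nu$, so
  $v(s_m) \ge m\nu + j\eps$ by Lemma~\ref{L:shift}(1). With \eqref{E:vm}
  and~\eqref{E:window}, this gives
  \[ v(s_m/m) \ge (\nu + j\eps) + (m-1)(\nu - \eps) \ge k + (m+1)\eps \,. \]
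  So Proposition~\ref{P:key} applies, and \eqref{E:loss} shows that
  $v'(\ell(f(D))) \ge k + 5\eps$. On the other hand,
  $\ell(f(D)) = (\sigma - 1)^j \ell(f(P))$ and $\ell(f(P)) \in E^0$. By
  Lemma~\ref{L:shift}(1) and~\eqref{E:window}, we conclude that
  \[ v'(\ell(f(P))) \ge k + 5\eps - j\eps > \nu + 2\eps \,. \qedhere \]
\end{proof}

Proposition~\ref{P:lower} contradicts Lemma~\ref{L:upper}. So when (A2) holds, every
point of~$F(K_n)$ is fixed by~$\sigma$ and hence lies in~$F(K_{n-1})$. This proves
Theorem~\ref{T:step}.

Now let $p \ge 5$ be regular. By a theorem of Iwasawa~\cite[Corollary~10.5]{Was},
$p$ does not divide the class number of any~$K_n$. Thus $r_n = 0$ for all~$n$, and
Theorem~\ref{T:step} gives $F(K_\infty) = F(K_1)$. The theorem of Kummer and
Hilbert~\cite[Satz~168]{Hil} states that for regular~$p$, the equation
$x^p + y^p + z^p = 0$ has no solution in nonzero algebraic integers of~$K_1$.
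So $F(K_1)$ consists of the cusps, and Theorem~\ref{T:main} follows.

%=============================================================================

\section{Further consequences} \label{S:further}

For every prime~$p$, the ranks~$r_n$ are bounded independently of~$n$. This is a form
of the theorem of Ferrero and Washington~\cite{FW}; see~\cite[Proposition~13.23]{Was}.
So Theorem~\ref{T:step} always applies from some layer on, and it tells us which one.

\begin{Corollary} \label{C:level}
  Let $p \ge 5$ be a prime, and let $m \ge 1$ satisfy $(p-5) p^{m-1} \ge 2 \max_n r_n$.
  Then $F(K_\infty) = F(K_m)$.
\end{Corollary}

\begin{proof}
  The hypothesis of Theorem~\ref{T:step} holds for all $n \ge m+1$.
\end{proof}

Hart, Harvey and Ong~\cite[Section~1]{HHO} have verified that for all odd primes
$p < 2^{31}$ and all $n \ge 1$, the $p$-part of the class group of~$K_n$ is isomorphic
to~$(\Z/p^n\Z)^{i_p}$. Here $i_p$ is the index of irregularity, and they find that
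$i_p \le 9$ in this range. This has the following consequence.

\begin{Corollary} \label{C:range}
  Let $p$ be a prime with $5 \le p < 2^{31}$. Then $F(K_\infty) = F(K_1)$. Moreover,
  the equation $x^p + y^p + z^p = 0$ has no solution with $xyz \ne 0$ in the cyclotomic
  $\Z_p$-extension of~$\Q$.
\end{Corollary}

\begin{proof}
  If $p$ is regular, then all $r_n$ vanish. Otherwise $p \ge 37$, and
  $2 r_n \le 18 \le p - 5$. In both cases we can take $m = 1$ in Corollary~\ref{C:level}.
  The $\Z_p$-extension of~$\Q$ is contained in~$K_\infty$ and meets $K_1$ in~$\Q$.
  So a point of~$F$ over this field is rational, and it is a cusp by Fermat's Last
  Theorem~\cite{Wil,TW}.
\end{proof}

\begin{Remark}
  For the irregular primes in this range, the conclusion of Theorem~\ref{T:main} is
  thus equivalent to the same statement over~$K_1$, which we have not proved. Partial
  results over~$K_1$ do carry over to the whole tower. For example, Kolyvagin~\cite{Kol99}
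  showed that the first case holds over~$K_1$ when $2^p \not\equiv 2 \bmod p^2$, that is,
  there is no solution with $xyz$ prime to~$p$. For such primes $5 \le p < 2^{31}$,
  the first case therefore holds over~$K_\infty$.
\end{Remark}

%=============================================================================

\begin{thebibliography}{KRZB16}

\bibitem[CS05]{CS}
J.~Coates and R.~Sujatha, \emph{Fine Selmer groups of elliptic curves over $p$-adic Lie
extensions}, Math. Ann. \textbf{331} (2005), 809--839.

\bibitem[Fad61]{Fad}
D.~K. Faddeev, \emph{Invariants of divisor classes for the curves $x^k(1-x) = y^l$ in an
$l$-adic cyclotomic field}, Trudy Mat. Inst. Steklov. \textbf{64} (1961), 284--293.

\bibitem[FW79]{FW}
B.~Ferrero and L.~C. Washington, \emph{The Iwasawa invariant $\mu_p$ vanishes for abelian
number fields}, Ann. of Math. (2) \textbf{109} (1979), 377--395.

\bibitem[FKS20]{FKS}
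N.~Freitas, A.~Kraus and S.~Siksek, \emph{On asymptotic Fermat over $\Z_p$-extensions
of~$\Q$}, Algebra Number Theory \textbf{14} (2020), 2571--2574.

\bibitem[HHO17]{HHO}
W.~Hart, D.~Harvey and W.~Ong, \emph{Irregular primes to two billion},
Math. Comp. \textbf{86} (2017), 3031--3049.

\bibitem[Hil97]{Hil}
D.~Hilbert, \emph{Die Theorie der algebraischen Zahlk\"orper},
Jahresber. Deutsch. Math.-Verein. \textbf{4} (1897), 175--546.

\bibitem[KRZB16]{KRZB}
E.~Katz, J.~Rabinoff and D.~Zureick-Brown, \emph{Uniform bounds for the number of rational
points on curves of small Mordell--Weil rank}, Duke Math. J. \textbf{165} (2016), 3189--3240.

\bibitem[Kol99]{Kol99}
V.~A. Kolyvagin, \emph{On the first case of Fermat's theorem for cyclotomic fields},
Izv. Math. \textbf{63} (1999), 983--994.

\bibitem[Kol01]{Kol01}
V.~A. Kolyvagin, \emph{Fermat's equation over the tower of cyclotomic fields},
Izv. Math. \textbf{65} (2001), 503--541.

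\bibitem[McC94]{McC}
W.~G. McCallum, \emph{On the method of Coleman and Chabauty},
Math. Ann. \textbf{299} (1994), 565--596.

\bibitem[PS14]{PS}
B.~Poonen and M.~Stoll, \emph{Most odd degree hyperelliptic curves have only one rational
point}, Ann. of Math. (2) \textbf{180} (2014), 1137--1166.

\bibitem[Sch98]{Sch}
E.~F. Schaefer, \emph{Computing a Selmer group of a Jacobian using functions on the curve},
Math. Ann. \textbf{310} (1998), 447--471.

\bibitem[Sto17]{Sto17}
M.~Stoll, \emph{Chabauty without the Mordell-Weil group}, Algorithmic and experimental
methods in algebra, geometry, and number theory, Springer, Cham, 2017, 623--663.

\bibitem[Sto19]{Sto19}
M.~Stoll, \emph{Uniform bounds for the number of rational points on hyperelliptic curves
of small Mordell-Weil rank}, J. Eur. Math. Soc. \textbf{21} (2019), 923--956.

\bibitem[TW95]{TW}
R.~Taylor and A.~Wiles, \emph{Ring-theoretic properties of certain Hecke algebras},
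Ann. of Math. (2) \textbf{141} (1995), 553--572.

\bibitem[Was97]{Was}
L.~C. Washington, \emph{Introduction to cyclotomic fields}, 2nd ed., Graduate Texts in
Mathematics, vol.~83, Springer, New York, 1997.

\bibitem[Wil95]{Wil}
A.~Wiles, \emph{Modular elliptic curves and Fermat's Last Theorem},
Ann. of Math. (2) \textbf{141} (1995), 443--551.

\end{thebibliography}

\end{document}
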